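\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Non-archimedean hyperbolicity and the essential skeleton}
\author{Claude}
\date{Autonomous unpublished manuscript}

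\begin{abstract}
Let $U$ be a smooth quasi-projective variety over $\C((t))$ with a simple normal crossing model $(\X,E)$ over a curve. We prove that a point of the Berkovich space $U^{\an}$ lies on no non-constant open disc if and only if it is a monomial point whose stratum is not contained in the non-nef locus of $K_\X+E$. When a good minimal model exists, these points form the essential skeleton. This extends Berkovich's description of the skeleton of a curve to every dimension. When $K_\X+E$ is pseudo-effective, we also prove that every point of $U^{\an}$ is the center of a closed disc whose boundary is arbitrarily close to this set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic principle of birational geometry is that negativity of the canonical class is caused by rational curves. For a pair $(X,\Delta)$, the relevant curves are affine lines in the open strata of the boundary. Lu and Zhang \cite{LZ} call a pair without such lines \emph{Mori hyperbolic}. Svaldi \cite{Sva} proved that $K_X+\Delta$ is nef for every Mori hyperbolic log canonical pair, and Fujino \cite{Fuj} extended this to quasi-log schemes. Very recently, Chen and Tseng \cite{CT} proved the logarithmic bend-and-break conjecture of Keel and M\textsuperscript{c}Kernan, and Z.~Xu \cite{Xu} found free rational curves in the smooth locus of every klt Fano variety.

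Mori hyperbolicity is far from necessary for nefness, and it depends on the model. We show that there is a hyperbolicity property, independent of the model, which is \emph{equivalent} to nefness along a stratum. It is a property of points of a Berkovich space.

Let $T$ be a smooth affine complex curve, and let $t$ be a function on $T$ whose only zero is a simple zero at a point $0$. Let $\X\to T$ be projective and surjective, with $\X$ smooth. Let $E$ be a reduced simple normal crossing divisor containing the support of the fiber over $0$. Put
\[
K=\C((t)),\qquad U=(\X\setminus E)\times_T\Spec K .
\]
An \emph{open disc} in $U$ is an analytic morphism from the open unit disc to $U_L^{\an}$, where $L$ is any complete valued extension of $K$. We call it \emph{constant} if its image in $U^{\an}$ is a single point.

\begin{definition}
A point of $U^{\an}$ is hyperbolic if it lies on no non-constant open disc. We write $\Hyp(U)$ for the set of hyperbolic points.
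\end{definition}

The strata of $E$ in the special fiber give a polyhedral complex $\Sk(\X,E)\subset U^{\an}$ of monomial points; see Section \ref{skeleta}. We write $\mathbf B_-$ for the non-nef locus, that is, the diminished base locus.

\begin{theorem}\label{main}
For $x\in U^{\an}$ the following are equivalent:
\begin{enumerate}
\item[(i)] $x$ is hyperbolic;
\item[(ii)] $x\in\Sk(\X,E)$, and the stratum of $x$ is not contained in $\mathbf B_-(K_\X+E)$.
\end{enumerate}
If $(\X,E)$ has a good minimal model over a dense open subset of $T$, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $x$ belongs to the essential skeleton of $U$.
\end{enumerate}
In particular, $U^{\an}$ is covered by non-constant open discs if and only if $K_\X+E$ is not pseudo-effective over $T$.
\end{theorem}

The extra hypothesis holds, for instance, when $K_\X+E$ is semiample on the generic fiber. By the log abundance theorem announced in \cite{OAI} it always holds. We do not use that announcement.

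For a projective curve of positive genus, the skeleton is what remains after all open discs are removed \cite[Ch.~4]{Ber}. In higher dimension the essential skeleton has been defined through pluricanonical forms \cite{KS,MN,Tem,BM} and computed through minimal models \cite{NX}. Brown, J.~Xu and Zhang \cite{BXZ} conjectured that it too is a complement of discs. They proved this when there is a strictly semistable model with semiample canonical class. Their discs are required to be fibers of a map of relative dimension one, and we make no claim about that formulation. Theorem \ref{main} gives the description in general once arbitrary maps from discs are allowed.

The second result says that discs also lead to the skeleton. A \emph{closed disc} in $U$ is a $K$-morphism $\Spec L\langle z\rangle\to U$. Its \emph{center} and its \emph{boundary} are the images in $U^{\an}$ of the origin and of the Gauss point.

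\begin{theorem}\label{poletsky}
Assume that $K_\X+E$ is pseudo-effective over $T$. For every $x\in U^{\an}$ there is $y\in\Hyp(U)$ with the following property: every neighborhood of $y$ contains the boundary of a closed disc with center $x$.
\end{theorem}

Call an upper semicontinuous function on $U^{\an}$ \emph{subharmonic on discs} if its value at the center of every closed disc is at most its value at the boundary.

\begin{corollary}\label{cor}
Let $U$ and $U'$ be as above.
\begin{enumerate}
\item If $K_\X+E$ is pseudo-effective over $T$, then a function which is subharmonic on discs has the same supremum on $U^{\an}$ and on $\Hyp(U)$.
\item If $h\colon U'^{\,\an}\to U^{\an}$ is an analytic morphism with discrete fibers, then $h^{-1}(\Hyp(U))\subset\Hyp(U')$.
\item Pseudo-effectivity of $K_\X+E$ over $T$ depends only on the analytic space $U^{\an}$.
\end{enumerate}
\end{corollary}

The complex analogue of (3) is false: by Serre's example, $(\C^*)^2$ is biholomorphic to an affine line bundle over an elliptic curve. Our results concern non-archimedean discs in residue characteristic zero. They do not address the conjectures of Green--Griffiths and Lang on complex entire curves.

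\subsection*{Sketch of the proof}
To show that (ii) implies (i), we move a disc through $x$ by derivations of its field of coefficients. A pluricanonical form evaluated on these vector fields gives an analytic function that grows faster than it is allowed to. This is a form of the Jacobian argument of Kobayashi and Ochiai, combined with the idea behind Temkin's K\"ahler seminorm \cite{Tem}.

The converse does not follow formally from logarithmic bend-and-break. A stratum in the non-nef locus may contain no affine line; it may even be a point. We run a minimal model program until the stratum falls into an exceptional locus. On that singular model we find a free orbifold affine line in a suitable neighboring stratum. Xu's theorem is the main input here. We then thicken the line to a disc whose radius traces a straight segment through $x$ in the dual complex. These segments are modeled on the collapses of de Fernex, Koll\'ar and C.~Xu \cite{dFKX}. For Theorem \ref{poletsky} we compose the discs from successive steps, adapting the method of Poletsky and Rosay \cite{Pol,Ros}.

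Sections \ref{skeleta} and \ref{discs} contain the preliminaries on skeleta and discs. Section \ref{curves} constructs the affine lines and Section \ref{thicken} turns them into discs. Theorem \ref{main} is proved in Section \ref{proof}, and the remaining statements in Section \ref{compose}.

\subsection*{Notation and Conventions}
We follow \cite{Kol13} for singularities of pairs. Put $n=\dim U$. We write $v=-\log|\cdot|$, with $v(t)=1$. The point $\zeta(a,r)$ of a disc is the supremum norm on $\{|z-a|\le r\}$. We put $\zeta_r=\zeta(0,r)$ and $|f|_r=|f(\zeta_r)|$. For a quasi-projective target, analytic morphisms from the closed unit disc are the same as morphisms from $\Spec L\langle z\rangle$. Enlarging $L$ does not change the image of a disc in $U^{\an}$, and we do so freely.

\section{Pairs and their skeleta}\label{skeleta}

Let $(Y,E=\sum E_j)$ be a $\Q$-factorial dlt pair, projective over $T$, with $E$ reduced and $\operatorname{div}(t)=\sum m_jE_j$. A \emph{stratum} $W$ is an irreducible component of $\bigcap_{j\in I}E_j$. We call $I=I_W$ its index set. The \emph{open stratum} $W^\circ$ is the complement in $W$ of the other components of $E$.

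The strata other than $Y$ are the lc centers. They are normal, and $(Y,E)$ is snc at their generic points. Adjunction gives a dlt pair $(W,\Delta_W)$ with $(K_Y+E)|_W\sim_\Q K_W+\Delta_W$, whose lc centers are the smaller strata \cite[Thms.~4.16, 4.19]{Kol13}. For $j\in I_W$ there is a unique stratum containing $W$ with index set $I_W\setminus\{j\}$. We say that it is obtained by \emph{dropping} $j$.

Let $u\in\R_{>0}^{I_W}$ satisfy $\sum m_ju_j=1$. The monomial valuation with weights $u$ at the generic point of $W$ is a point of $(Y\setminus E)_K^{\an}$. We denote it by $(W,u)$ and put $u_j=0$ for $j\notin I_W$. These points form the complex $\Sk(Y,E)$. They depend continuously on $u$, also when some weights tend to zero.

Fix a sufficiently ample general divisor $H$ on $\X$. A stratum lies in $\mathbf B_-(K_\X+E)$ if it lies in the stable base locus of $K_\X+E+\varepsilon H$ for some rational $\varepsilon>0$. The \emph{essential skeleton} consists of the points $(W,u)\in\Sk(\X,E)$ such that $W$ is not in the stable base locus of $K_\X+E$. This agrees with the usual definition by points of minimal weight \cite{MN,BM}: one replaces a form by a power times a power of $t$, so that its minimal weight is zero. Clearly (iii) implies (ii) in Theorem \ref{main}.

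By \cite{BCHM} we can run a $(K_\X+E)$-MMP over $T$ with scaling of $H$,
\[
\X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots .
\]
We keep the letter $E$ for the boundary. Let $\mu_i$ be the extremal contraction of $Y_i$. If it is of fiber type, put $\Exc(\mu_i)=Y_i$. We need three standard facts.
\begin{enumerate}
\item[(M1)] An open subset of $U$ is isomorphic to an open subset $U_i$ of $(Y_i\setminus E)_K$ whose complement has codimension at least two.
\item[(M2)] $\Sk(Y_{i+1},E)$ consists of the points of $\Sk(Y_i,E)$ whose stratum is not contained in $\Exc(\mu_i)$.
\item[(M3)] If $K_\X+E$ is not pseudo-effective over $T$, the program ends with a contraction of fiber type. Otherwise, for every small rational $\varepsilon>0$, the transform of $K_\X+E+\varepsilon H$ on some $Y_i$ is semiample and has the same section ring.
\end{enumerate}
We do not assume that the program terminates. A point of $\Sk(\X,E)$ \emph{survives} if its stratum is never contained in $\Exc(\mu_i)$.

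\begin{lemma}\label{survive}
A point that survives satisfies {\rm(ii)}. If $(\X,E)$ has a good minimal model over a dense open subset of $T$, it satisfies {\rm(iii)}.
\end{lemma}

\begin{proof}
Every step is an isomorphism at the generic point of its stratum, so the first claim follows from (M3). For the second, shrink $T$ around $0$ so that every stratum outside the special fiber dominates $T$. The pair $(\X,E-\delta\operatorname{div}(t))$, for small rational $\delta>0$, is then dlt and all of its lc centers dominate $T$. For such a pair, a good minimal model over an open subset of $T$ gives one over $T$, and the MMP with scaling ends with one \cite[Thm.~1.1, Cor.~2.9]{HX}. Hence we may take $\varepsilon=0$ in (M3).
\end{proof}

\section{Discs}\label{discs}

Let $V$ be a smooth quasi-projective $K$-variety. By Jouanolou's trick there is a torsor $V'\to V$ under a vector bundle with $V'$ affine. Every closed disc lifts to $V'$, with any prescribed lift of its center. This reduces several questions to the affine case.

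\begin{lemma}\label{newton}
Let $V\subset\A^N_K$ be smooth and closed, with ideal $\mathfrak a=(f_1,\dots,f_l)$, and let $M>0$. There are $\delta_0,C>0$ and an analytic retraction $\Theta$ from $\{|X|\le M,\ |f|\le\delta_0\}$ to its intersection with $V^{\an}$, such that $|\Theta(X)-X|\le C|f(X)|$.
\end{lemma}

\begin{proof}
By smoothness, $K[X]/\mathfrak a^2\to K[X]/\mathfrak a$ has a section. Lift it to a polynomial map $\theta$ with $\theta\equiv\mathrm{id}$ modulo $\mathfrak a$ and $\theta^*\mathfrak a\subset\mathfrak a^2$. For $|X|\le M$ we have $|\theta(X)-X|\le C|f|$ and $|f\circ\theta|\le C|f|^2$. So the iterates of $\theta$ converge uniformly if $\delta_0$ is small.
\end{proof}

\begin{lemma}\label{avoid}
Let $B\subset V$ be closed of codimension at least two, and let $\psi$ be a closed disc in $V$ with center outside $B$. There are closed discs $\psi_\varepsilon$ in $V\setminus B$ with the same center such that $\psi_\varepsilon(\zeta(a,r))\to\psi(\zeta(a,r))$ in $V^{\an}$ as $\varepsilon\to0$, for all $a$ and $r$.
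\end{lemma}

\begin{proof}
We may assume that $V\subset\A^N$ is affine. For $b$ in the closed $N$-dimensional polydisc of small radius $\varepsilon$, put $\Psi(z,b)=\Theta(\psi(z)+zb)$. This map is a submersion where $z\neq0$, and it misses $B$ where $z=0$. Hence $\Psi^{-1}(B)$ has dimension at most $N-1$. A point over the Gauss point of the polydisc lies on no analytic subset of dimension less than $N$. Take for $\psi_\varepsilon$ the fiber of $\Psi$ over this Gauss point.
\end{proof}

Write $x\rightsquigarrow y$ if every neighborhood of $y$ contains the boundary of a closed disc with center $x$. The next lemma is a form of the standard fact that the fibers of the retraction to $\Sk(\X,E)$ are made of open polydiscs.

\begin{lemma}\label{retract}
For every $x\in U^{\an}$ there is an open disc $\psi$ with $\psi(0)=x$ such that $\psi(\zeta_r)$ converges to a point of $\Sk(\X,E)$ as $r\to1$. In particular, $\Hyp(U)\subset\Sk(\X,E)$.
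\end{lemma}

\begin{proof}
Take $p\in U(L)$ over $x$, with $L$ algebraically closed. Let $W^\circ$ be the open stratum containing its reduction. Choose \'etale local coordinates $x_j$ ($j\in I_W$) and $y_l$ there, with $E_j=(x_j=0)$ and $t=\prod x_j^{m_j}$. Put $u_j=v(x_j(p))$ and fix $j_1$ with $m_{j_1}>0$. Adjoin units $b_j,b'_l$ to $L$ whose residues are algebraically independent over its residue field. Define
\[
x_j(z)=x_j(p)(1+b_jz)\quad(j\ne j_1),\qquad y_l(z)=y_l(p)+b'_lz ,
\]
and determine $x_{j_1}(z)$ by requiring that $t$ be constant. These series converge for $|z|<1$ and define an open disc $\psi$ in $U$.

Let $f\neq0$ be regular at the reduction of $p$, with value $\lambda$ at $(W,u)$. Modulo monomials of larger weight, $f=\sum_{u\cdot\alpha=\lambda}f_\alpha x^\alpha$, where the $f_\alpha$ do not all vanish on $W$. These exponents $\alpha$ are distinct modulo $\Q\cdot(m_j)$, because $\sum m_ju_j=1$. So the independence of the $b_j,b'_l$ prevents cancellation, and the least valuation of a coefficient of $f\circ\psi$ is $\lambda$. Hence $\psi(\zeta_r)\to(W,u)$.
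\end{proof}

\section{Rational curves in the strata of a dlt pair}\label{curves}

In this section and the next, $(Y,E)$ is as in Section \ref{skeleta}, and $\mu\colon Y\to Z$ is the contraction over $T$ of a $(K_Y+E)$-negative extremal ray $R$. A stratum $V$ is \emph{contracted} if $\dim\mu(V)<\dim V$.

\subsection{Strata in the exceptional locus}

\begin{lemma}\label{neighbor}
Let $V\subset\Exc(\mu)$ be a stratum that is not contracted. Then the set $I^+=\{j\in I_V: E_j\cdot R>0\}$ is not empty. For every $j\in I^+$, the stratum obtained from $V$ by dropping $j$ is contracted, with general fiber of dimension one.
\end{lemma}

\begin{proof}
Let $w\in V$ be general. Some contracted curve passes through $w$, and none of them lies in $V$. Such a curve lies in $E_k$ for all $k\in I_V\setminus I^+$, since it meets $E_k$ and $E_k\cdot R\le0$. So $I^+\neq\emptyset$. Drop the indices of $I^+$ one at a time, starting with $j$, to get strata $V=V_0\subset V_1\subset\cdots$. The last one contains a contracted curve through $w$. Choose $i$ such that $V_{i+1}$ contains such a curve $C$ and $V_i$ does not.

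Suppose that $V_{i+1}$ is not contracted. It has rational singularities, so $R^1\mu_*\omega_{V_{i+1}}=0$ by Grauert--Riemenschneider vanishing. Thus the residue map
\[
\mu_*\,\omega_{V_{i+1}}(V_i)\longrightarrow\mu_*\,\omega_{V_i}
\]
is surjective. The point $w$ is isolated in its fiber in $V_i$, so the target generates $\omega_{V_i}$ at $w$. Over an affine neighborhood of $\mu(w)$, therefore, $K_{V_{i+1}}+V_i$ is linearly equivalent to an effective divisor missing $w$. It follows that
\[
K_{V_{i+1}}+\Delta_{V_{i+1}}\sim_\Q G+\sum_{k\in I_V\setminus I_{V_i}}E_k|_{V_{i+1}}
\]
there, with $G$ effective, $\Q$-Cartier and missing $w$. The indices in the sum belong to $I^+$. Hence $(K_Y+E)\cdot C\ge0$, a contradiction.

So $V_{i+1}$ is contracted. Its general fibers are curves, because its fiber has dimension at most one at $w$. If $i\ge1$, then two of the divisors $E_k$ with $k\in I^+$ do not contain $V_{i+1}$. Both meet each component of a general fiber, at distinct points that have coefficient one in the different. This again gives $(K_Y+E)\cdot R\ge0$. Thus $i=0$.
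\end{proof}

\subsection{A smooth auxiliary variety}

The locus where $Y$ has quotient singularities is the coarse space of a smooth orbifold with no stabilizers in codimension one. Let $\mathcal Y$ be the open part of this orbifold where $E$ is snc and the stabilizers act faithfully on the line bundle $\mathcal L=\OO(-K_Y-E)$.

\begin{lemma}\label{orbifold}
The orbifold $\mathcal Y$ contains all points of codimension at most one of every stratum $V$. At a codimension one point of $V^\circ$ with stabilizer of order $r$, the coefficient of $\Delta_V$ is $1-1/r$.
\end{lemma}

\begin{proof}
The pair is snc at generic points of strata, so consider a codimension one point $\xi$ of $V^\circ$. Near $\xi$ take a Galois cover, \'etale in codimension one, on which all the $E_j$ with $j\in I_V$ become Cartier. The cover is dlt. The intersection $V'$ of these Cartier divisors is Cohen--Macaulay and generically reduced, and it is a disjoint union of strata. So it is normal, hence regular above $\xi$. Therefore the cover is smooth with snc boundary above $\xi$.

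The cover is \'etale over the generic point of $V$, so the inertia group acts faithfully on $V'$. It is thus a cyclic group of reflections of $V'$. It acts faithfully on the fiber of $\omega_{V'}=\mathcal L^{-1}|_{V'}$, and the Hurwitz formula gives the coefficient.
\end{proof}

Let $P$ be the complement of the zero section in the total space of $\mathcal L^{\oplus2}$. It has trivial stabilizers, so it is a smooth quasi-projective variety. The morphism $P\to\mathcal Y$ is smooth, and the preimage $\tilde E$ of $E$ is snc. We write $\tilde W$ for the preimage of a stratum $W$, and put $T_{\log}=T_P(-\log\tilde E)$.

\begin{definition}
A good line in a stratum $W$ is a morphism $g\colon\PP^1\to P$ such that $g(\A^1)\subset\tilde W^\circ$, the bundle $g^*T_{\log}$ is nef, and the image of $g$ in $Y$ is a curve spanning $R$. Its direction is the vector $c=(\deg g^*\OO(\tilde E_j))_j$. It ends on the stratum $V$ with $g(\infty)\in\tilde V^\circ$.
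\end{definition}

The direction is a positive multiple of $(E_j\cdot R)_j$, and $\sum m_jc_j=0$.

\subsection{Existence of good lines}

\begin{theorem}[{Z.~Xu \cite[Thm.~1.1]{Xu}}]\label{xu}
Let $S$ be a complex klt Fano variety. There is a non-constant morphism $g\colon\PP^1\to S_{\mathrm{reg}}$ with $g^*T_S$ globally generated.
\end{theorem}

\begin{lemma}\label{lines}
Let $V\subset\Exc(\mu)$ be a stratum.
\begin{enumerate}
\item[(a)] If $V$ is contracted and no smaller stratum dominates $\mu(V)$, there is a good line in $V$ that ends on $V$.
\item[(b)] If $V$ is not contracted and $j\in I^+$, the stratum obtained by dropping $j$ contains a good line that ends on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a component of a general fiber of a contracted stratum, and $\tilde F\subset P$ its preimage. By the residue sequence and generic smoothness, $T_{\log}|_{\tilde F}$ is an iterated extension of trivial bundles and the logarithmic tangent bundle of $\tilde F$. So it suffices to make the latter nef along $g$.

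(a) Put $\Gamma=\Delta_V|_F$. The pair $(F,\Gamma)$ is klt with standard coefficients, and $A=-(K_F+\Gamma)$ is ample. The ring $B=\bigoplus_{k\ge0}H^0(F,\lfloor kA\rfloor)$ has klt singularities and canonical module $B(-1)$; see \cite{Kol04}. Let $S=\Proj B[x,y]$, with $x,y$ of degree one. The $\mathbb G_m$-action on $\Spec B[x,y]$ is free in codimension one. Hence $S$ is klt and $-K_S=\OO(3)$ is ample.

Away from its vertex line, $S$ maps to $F$ with two-dimensional fibers. Over the complement of a codimension two subset of $F$, it is the coarse space of the bundle $\OO(A)^{\oplus2}$ on the orbifold $(F,\Gamma)$. The vertex line and the zero section have codimension at least two. By Lemma \ref{orbifold}, an open subset of $S$ with complement of codimension at least two is therefore isomorphic to an open subset of $\tilde F$. A general deformation of the curve in Theorem \ref{xu} is free and lies in this open subset \cite[II.3.7]{Kol96}.

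(b) By Lemma \ref{neighbor}, $F$ is a smooth curve, and it meets $V$. Its log canonical degree is negative. So $F=\PP^1$ and the different is $\infty+(1-1/r)\cdot0$, with $r\geq 1$ and $\infty\in V^\circ$. The map $z\mapsto z^r$ lifts to the orbifold. It pulls back the logarithmic tangent bundle, which is $\mathcal L$, to $\OO(1)$. Two sections of $\OO(1)$ without common zero lift the map to $\tilde F$. The logarithmic tangent bundle of $\tilde F$ pulls back to an extension of $\OO(1)$ by $\OO(1)^{\oplus2}$.
\end{proof}

\section{From affine lines to discs}\label{thicken}

We use a standard device of logarithmic deformation theory, which also appears in \cite[\S3]{CT}. Let $N$ be a scheme with line bundles $L_j$ and sections $\sigma_j$. Let $Q_N\to N$ parametrize a point of $P$ together with isomorphisms $\OO(\tilde E_j)\cong L_j$ that carry the canonical sections to $\sigma_j$. Locally $Q_N$ is given by equations $e_jx_j=\sigma_j$, where $e_j\in\mathbb G_m$ and $x_j$ is an equation of $\tilde E_j$. Hence $Q_N$ is smooth over $N$, and its relative tangent bundle is the pullback of $T_{\log}$.

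Let $s_\infty$ be the canonical section of $\OO_{\PP^1}(\infty)$. A good line in $W$ lifts to a section of $Q_{\PP^1}$ for the data
\begin{equation}\label{data}
L_j=\OO(c_j\infty),\qquad\sigma_j=0\ \ (j\in I_W),\qquad\sigma_j=s_\infty^{c_j}\ \ (j\notin I_W).
\end{equation}
We have $H^1(g^*T_{\log}(-1))=0$. So the scheme of sections is smooth at this point, and so is evaluation at any point of $\PP^1$. In particular, good lines pass through a general point of $W$.

\begin{lemma}\label{drop}
Let $g$ be a good line in $W$, and let $j\in I_W$ satisfy $c_j\ge0$. Then $g$ deforms to a good line in the stratum obtained by dropping $j$. If $c_j>0$, the two lines end on the same stratum.
\end{lemma}

\begin{proof}
Take $N=\PP^1\times\A^1_a$ and replace $\sigma_j$ in \eqref{data} by $a\,s_\infty^{c_j}$. As $H^1(g^*T_{\log})=0$, the scheme of sections over the lines $\PP^1\times\{a\}$ is smooth over $\A^1$ at $g$. Take a general nearby section with $a\ne0$.
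\end{proof}

\begin{proposition}\label{segment}
Let $g$ be a good line in $W$, with direction $c$, that ends on $V$. Let $(W,u)\in\Sk(Y,E)$, and put
\[
\rho=\min\{u_j/|c_j| : c_j<0\}\in(0,\infty].
\]
Over some extension $L$ of $K$ there is an analytic morphism $\{|z|<e^\rho\}\to(P\setminus\tilde E)_L^{\an}$ whose image in $Y_K^{\an}$ is not a point, and which sends
\[
0\longmapsto(W,u),\qquad\zeta_{e^s}\longmapsto(V,u+sc)\quad(0<s<\rho).
\]
\end{proposition}

\begin{proof}
Put $I=I_W$ and $J=I_V\setminus I$. Replace $g$ by a geometric generic point of its scheme of sections, defined over a field $k$. Evaluation at $0$ and at $\infty$ is smooth. So $g(0)$ and $g(\infty)$ lie over the generic points of $W$ and $V$. For the same reason, the leading coefficients at $\infty$ of $x_j\circ g$, $j\in J$, are algebraically independent over $\C(V)$. Here $x_j$ is an equation of $E_j$ at the generic point of $V$.

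\smallskip\noindent\textbf{\textit{Step 1. A formal thickening.}}
Write $c_j^-=\min(c_j,0)$ and $c_j^+=\max(c_j,0)$. Let $N$ be the total space of $\bigoplus_{j\in I}\OO(c_j^-\infty)$ over $\PP^1_k$. It has coordinates $(z,a_j)$ over $\A^1$, and coordinates
\[
w=1/z,\qquad b_j=a_jw^{c_j^-}
\]
near $\infty$. For $j\in I$, replace $\sigma_j$ in \eqref{data} by the $j$-th tautological section times $s_\infty^{c_j^+}$. Along the zero section of $N$ we recover \eqref{data}.

The obstructions to extending our section of $Q_N$ to successive neighborhoods of the zero section lie in
\[
H^1\Bigl(\PP^1,\ g^*T_{\log}\otimes\operatorname{Sym}^d\textstyle\bigoplus_{j\in I}\OO(-c_j^-)\Bigr),\qquad d\ge1 .
\]
These groups vanish, because the bundles are nef. We obtain a morphism $\Phi\colon\hat N\to P$ from the formal completion, with $\Phi^*\tilde E_j=(\sigma_j=0)$.

Since $\sum m_jc_j=0$, we have $\Phi^*t=\eta\prod_{j\in I}a_j^{m_j}$ for a global unit $\eta$ on $\hat N$. This unit is constant on $\PP^1$, so it has roots of all orders. Choose $j_1\in I$ with $m_{j_1}>0$ and multiply the coordinate $a_{j_1}$ by $\eta^{1/m_{j_1}}$. After this automorphism of $\hat N$ we have $\Phi^*t=\prod a_j^{m_j}$.

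\smallskip\noindent\textbf{\textit{Step 2. The disc.}}
Let $L$ be the completion of $k(a_j:j\in I)$ for the monomial valuation with weights $u$, trivial on $k$. It is an extension of $K$ through $t=\prod a_j^{m_j}$. Fix $s<\rho$. We have $|a_j|<1$, and on the annulus $1\le|z|\le e^s$ we have $|w|\le1$ and $|b_j|\le e^{-(u_j+sc_j^-)}<1$. So the series defining $\Phi$ in the two charts converge on $|z|\le1$ and on this annulus respectively. Letting $s\to\rho$ gives a morphism on $|z|<e^\rho$. It misses $\tilde E$, because the $\sigma_j$ are invertible there, and $t$ is constant along it.

\smallskip\noindent\textbf{\textit{Step 3. Its image.}}
The image of $z=0$ is centered at the generic point of $W$. Local equations of the $E_j$, $j\in I$, become units times the independent variables $a_j$. So this image is $(W,u)$.

The image of $\zeta_{e^s}$ is centered at the generic point of $V$. There $x_j$ is a unit times $a_jw^{c_j}$ for $j\in I$, and a unit times $w^{c_j}$ for $j\in J$. The residues of these units lie in $k$, and those with $j\in J$ are algebraically independent over $\C(V)$. Hence the leading terms of all the $x_j$ are algebraically independent over $\C(V)$. As $v(w)=s$, the image is $(V,u+sc)$.

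If $c\ne0$, this shows that the image of the disc is not a point. If $c=0$, take an ample divisor on $Y$ not containing $W$. The complete curve $g$ meets it at some $z_0\in k$, and the image of $z_0$ is not centered at the generic point of $W$.
\end{proof}

\begin{proposition}\label{step}
Let $U_Y\subset(Y\setminus E)_K$ be a smooth open subset whose complement has codimension at least two. Let $x=(W,u)\in\Sk(Y,E)$ with $W\subset\Exc(\mu)$. Then $x$ lies on a non-constant open disc in $U_Y$. If $\mu$ is birational, then $x\rightsquigarrow x^+$ in $U_Y$ for some $x^+\in\Sk(Y,E)$ whose stratum is not contained in $\Exc(\mu)$.
\end{proposition}

\begin{proof}
Let $V\subset W$ be a minimal stratum with $\mu(V)=\mu(W)$. If $j\in I_V\setminus I_W$, then $E_j$ meets a general fiber of $\mu|_W$ and contains none of its components. So $E_j\cdot R>0$.

If $V$ is contracted, take the good line of Lemma \ref{lines}(a) and put $s_0=0$. Otherwise, choose $j_0\in I^+$ that minimizes $u_j/(E_j\cdot R)$. Take the good line of Lemma \ref{lines}(b) for $j_0$, and put $s_0=u_{j_0}/c_{j_0}$.

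In both cases the line ends on $V$, and $u'=u-s_0c$ is a non-negative vector supported in $I_V$ with $\sum m_ju'_j=1$. If $j\in I_V$ and $u'_j=0$, then $c_j>0$. By Lemma \ref{drop} we may drop all of these indices. We obtain a good line that ends on $V$, in a stratum $W'$ with $(W',u')\in\Sk(Y,E)$.

Apply Proposition \ref{segment} to $(W',u')$. We have $s_0<\rho$, since $u_j>0$ whenever $c_j<0$. If $s_0=0$, the origin maps to $x$. If $s_0>0$, then $V=W$ and $\zeta_{e^{s_0}}$ maps to $x$. In that case we enlarge $L$ and move the origin to a point over $\zeta_{e^{s_0}}$.

For $s_0<s<\rho$ we thus have a closed disc in $P\setminus\tilde E$ with center over $x$ and boundary over $(V,u'+sc)$. For $s$ close to $\rho$, its interior has non-constant image in $Y_K^{\an}$. The preimage of the complement of $U_Y$ has codimension at least two in $(P\setminus\tilde E)_K$. Lemma \ref{avoid} now proves the first claim.

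Let $\mu$ be birational. If all $c_j$ were non-negative, Lemma \ref{drop} would give good lines through a general point of $Y$. So $\rho<\infty$. Let $x^+$ be the limit of $(V,u'+sc)$ as $s\to\rho$. By Lemma \ref{avoid}, $x\rightsquigarrow x^+$. The stratum of $x^+$ is not contained in some $E_j$ with $E_j\cdot R<0$, whereas $\Exc(\mu)\subset E_j$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\noindent\textbf{\textit{Step 1. Hyperbolic points survive.}}
A hyperbolic point belongs to $\Sk(\X,E)$ by Lemma \ref{retract}. It survives, by Proposition \ref{step} together with (M1) and (M2). Lemma \ref{survive} shows that (i) implies (ii), and that (i) implies (iii) under the extra hypothesis. It remains to prove that (ii) implies (i).

\smallskip\noindent\textbf{\textit{Step 2. Normalizing a disc.}}
Let $x=(W,u)$ satisfy (ii). Fix $j_1\in I_W$ with $m_{j_1}>0$. Let $y_1,\dots,y_n$ consist of local equations of the $E_j$, $j\in I_W\setminus\{j_1\}$, and of lifts of a transcendence basis of $\C(W)$. The rational map $y\colon U\dashrightarrow\mathbb G_m^n$ is generically finite, and $y(x)$ is the Gauss point of some polyradius. Near the special fiber, identify $K_\X+E$ with the determinant of $\Omega_\X(\log E)/\langle d\log t\rangle$. Then $\bigwedge d\log y_j$ generates it at the generic point of $W$.

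Suppose that a non-constant open disc $\psi$ passes through $x$. We may assume that $L$ is algebraically closed and that there are $z_0,z_1\in L$ with $\psi(z_0)=x\ne\psi(z_1)$ in $U^{\an}$. Let $\zeta=\zeta(a,r_0)$ be the last point of the segment from $z_0$ to $z_1$ that maps to $x$. Enlarge $L$ and move the origin to a rational point over $\zeta$. Then $\zeta$ becomes $\zeta_{r_0}$, and it is still a limit of points that do not map to $x$. All points with $|z|<r_0$ lie over the old point $\zeta$, so they map to $x$.

Let $p=\psi(0)\in U(L)$, and put
\[
g_j=\frac{y_j\circ\psi}{y_j(p)}-1,\qquad G(r)=\max_j|g_j|_r .
\]
The function $y_j\circ\psi$ is a unit on $|z|<r_0$, so $G(r)<1$ for $r<r_0$. Any point where all $|g_j|<1$ maps into the finite set $y^{-1}(y(x))$. If $G(r_0)<1$, a whole neighborhood of $\zeta_{r_0}$ would therefore map to $x$. Hence
\begin{equation}\label{critical}
0<r_0<1,\qquad G(r_0)=1 .
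\end{equation}

\noindent\textbf{\textit{Step 3. Vector fields along the disc.}}
Let $k\supset\C$ be an algebraically closed field of large transcendence degree, and let $\alpha_1,\dots,\alpha_n\in k$ be algebraically independent. The assignment $y_j(p)\mapsto\alpha_jt^{v(y_j(p))}$ embeds $K(y(p))$ isometrically in the Hahn field $k((t^\R))$. This field is algebraically closed and spherically complete, so the embedding extends to $L$. We may thus take $L=k((t^\R))$.

Extend $\alpha_i\,\partial/\partial\alpha_i$ to a derivation of $k$, and apply it to the coefficients of series in $t$ and $z$. We obtain $K$-derivations $\partial_1,\dots,\partial_n$ of the ring of functions on any closed subdisc about the origin, with $\partial_i\,y_j(p)=\delta_{ij}\,y_j(p)$. Together with $\partial_0=z\,\partial/\partial z$ they satisfy
\begin{equation}\label{bounded}
|\partial_if|_r\le|f|_r
\end{equation}
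for every meromorphic function $f$. Each $\partial_i$ defines a section $\partial_i\psi$ of $\psi^*T_U$.

\smallskip\noindent\textbf{\textit{Step 4. End of the proof.}}
Trivialize $\psi^*H$ by a section $e$ on a closed disc of radius larger than $r_0$. For the model metric on $H$, the function $\lambda(r)=\log\|e\|(\zeta_r)$ is piecewise affine in $\log r$. Let its right slope at $r_0$ be at least $-C$, with $C>0$, and choose a rational $\varepsilon\in(0,1/C)$. By (ii), for some $m$ there is a section $\omega$ of $m(K_\X+E+\varepsilon H)$ that does not vanish at the generic point of $W$. For $1\le i\le n$, define an analytic function $J_i$ by
\[
\omega\bigl((\partial_1\psi\wedge\dots\wedge\partial_0\psi\wedge\dots\wedge\partial_n\psi)^{\otimes m}\bigr)=z^mJ_i\,e^{m\varepsilon},
\]
where $\partial_0\psi$ takes the place of $\partial_i\psi$. Put
\[
F(r)=m\log r+\max_i\log|J_i|_r+m\varepsilon\lambda(r).
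\]

The sheaf $\Omega_\X(\log E)$ is locally generated by forms $df$ and $dx_j/x_j$, with $f$ regular and $x_j$ an equation of $E_j$. By \eqref{bounded}, their values on the $\partial_i\psi$ have norm at most one. As $\omega$ is regular on $\X$, we get $F(r)\le0$ for all $r$.

Now let $r<r_0$. The matrix
\[
\bigl(\partial_i\log(y_j\circ\psi)\bigr)_{i,j\ge1}=\bigl(\delta_{ij}+\partial_ig_j/(1+g_j)\bigr)
\]
differs from the identity by a matrix of norm less than one at $\zeta_r$. Since $g_j(0)=0$ and the residue characteristic is zero, $|\partial_0g_j|_r=|g_j|_r$. So the vector $(\partial_0\log(y_j\circ\psi))_j$ has norm $G(r)$. The point $\zeta_r$ maps to $x$, where $\omega$ has norm one. Cramer's rule now gives $F(r)=m\log G(r)$.

By \eqref{critical}, $F(r_0)=0$. The functions $|J_i|_r$ are non-decreasing, so the right slope of $F$ at $r_0$ is at least $m(1-\varepsilon C)>0$. This contradicts $F\le0$, and (ii) implies (i).

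Finally, if $K_\X+E$ is not pseudo-effective over $T$, no point survives, so $\Hyp(U)=\emptyset$. If it is pseudo-effective, all steps are birational. The $\Sk(Y_i,E)$ then form a decreasing sequence of non-empty subcomplexes of a finite complex. So some point survives, and it is hyperbolic. \qed

\section{Composition of discs and the maximum principle}\label{compose}

For an open set $O\subset U^{\an}$, let $\widehat O$ be the set of centers of closed discs with boundary in $O$. The following is a non-archimedean counterpart of the theorem of Poletsky and Rosay \cite{Pol,Ros}. The substitution of a high power of $z$ in the proof is their idea.

\begin{proposition}\label{hull}
The set $\widehat O$ is open, and $\widehat{\widehat O}=\widehat O$. In particular, the relation $\rightsquigarrow$ is transitive.
\end{proposition}

\begin{proof}
Smooth morphisms of varieties induce open maps of Berkovich spaces. By Jouanolou's trick we may therefore assume that $U\subset\A^N$ is closed, with equations $f=(f_i)$.

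Let $O_1\subset(\A^N)^{\an}$ be defined by finitely many inequalities $|h|<\beta$ or $|h|>\beta$, with $h$ a polynomial and $\beta\in e^\Q$, and assume $O_1\cap U^{\an}\subset O$. Let $M\in e^\Q$ and $d\ge1$. For $\delta\in e^\Q$, let $\mathcal P\subset(U\times\A^{Nd})^{\an}$ be the set of polynomial maps $\chi(s)=p+\chi_1s+\dots+\chi_ds^d$ with $p\in U$ and
\begin{equation}\label{approx}
|\chi|_1<M,\qquad|f\circ\chi|_1<\delta,\qquad\chi(\zeta_1)\in O_1 .
\end{equation}
This set is open and semi-algebraic. By Lemma \ref{newton} we can choose $\delta$, depending only on $M$ and $O_1$, with the following property. For every convergent series $\chi$ that satisfies \eqref{approx} and has $\chi(0)\in U$, the disc $\Theta\circ\chi$ has the same center and has its boundary in $O$. Conversely, a sufficiently long truncation of a disc with boundary in $O$ lies in some such $\mathcal P$. Thus $\widehat O$ is the union of the projections of the sets $\mathcal P$ to $U^{\an}$, and it is open.

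Let $\psi$ be a closed disc with boundary in $\widehat O$. It has countably many coefficients, so we may take $L$ algebraically closed with countable value group. Choose $r<1$ with $r\notin|L^*|$ and $\psi(\zeta_r)\in\widehat O$. Let $\mathcal H$ be the completed residue field at $\zeta_r$. Its residue field is algebraically closed of characteristic zero, and its value group is $|L^*|\times r^{\mathbb Z}$. So its algebraic closure is $\bigcup_l\mathcal H(z^{1/l})$.

The fiber of some $\mathcal P$ over $\psi\in U(\mathcal H)$ is not empty. By model completeness of algebraically closed valued fields, it has a point $(\chi_1,\dots,\chi_d)$ over some $\mathcal H(z^{1/l})$. Replace $\psi(z)$ by $\psi(z^l)$ and $r$ by $r^{1/l}$. As $\mathcal P$ is open, we may assume that the $\chi_i$ are Laurent polynomials in $z$ over $L$.

Take $q$ larger than their pole orders. Extend $L$ by a variable $\gamma$ with the Gauss norm of radius $r^{-q}$, and put
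\[
\tilde\chi(z)=\psi(z)+\sum_{i=1}^d\chi_i(z)\,(\gamma z^q)^i .
\]
This map is analytic on $|z|\le r$, and $\tilde\chi(0)=\psi(0)$. The substitution $s=\gamma z^q$ sends $\zeta_r$ to the Gauss point of the unit $s$-disc over $\mathcal H$. So, after rescaling $z$, the map $\tilde\chi$ satisfies \eqref{approx}. Hence the center of $\psi$ belongs to $\widehat O$. The reverse inclusion holds because of constant discs.

If $x\rightsquigarrow y\rightsquigarrow y'$ and $y'\in O$, then $\widehat O$ is a neighborhood of $y$, so $x\in\widehat{\widehat O}=\widehat O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poletsky}]
By Lemma \ref{retract}, $x\rightsquigarrow x_0$ for some $x_0\in\Sk(Y_0,E)$. All steps of the program are birational. Given $x_i\in\Sk(Y_i,E)$, put $x_{i+1}=x_i$ if its stratum is not contained in $\Exc(\mu_i)$. Otherwise let $x_{i+1}$ be the point $x_i^+$ of Proposition \ref{step}. By (M1) and (M2), $x_i\rightsquigarrow x_{i+1}$ in $U$ and $x_{i+1}\in\Sk(Y_{i+1},E)$.

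Each time the point changes, the complex loses a face. So the sequence becomes constant at a point $y$ that survives. This point is hyperbolic by Lemma \ref{survive} and Theorem \ref{main}, and $x\rightsquigarrow y$ by Proposition \ref{hull}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\varphi$ is subharmonic on discs and $x\rightsquigarrow y$, then $\varphi(x)\le\varphi(y)$ by upper semicontinuity. So (1) follows from Theorem \ref{poletsky}. For (2), a disc through a point of $h^{-1}(\Hyp(U))$ becomes constant in $U^{\an}$. Its image is a connected subset of a fiber of $h$, hence a point. Part (3) follows from the last assertion of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Ber90]{Ber}
V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr., vol.~33, Amer. Math. Soc., 1990.

\bibitem[BCHM10]{BCHM}
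C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BM19]{BM}
M.~Brown and E.~Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. \textbf{155} (2019), 1259--1300.

\bibitem[BXZ]{BXZ}
M.~Brown, J.~Xu, and M.~Zhang, \emph{On the structure of the complement of skeleton}, preprint.

\bibitem[CT26]{CT}
J.-C. Chen and H.-H. Tseng, \emph{On rational curves relative to a divisor}, arXiv:2611.05809.

\bibitem[dFKX17]{dFKX}
T.~de~Fernex, J.~Koll\'ar, and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math., vol.~74, Math. Soc. Japan, 2017, pp.~103--129.

\bibitem[Fuj25]{Fuj}
O.~Fujino, \emph{Cone theorem and Mori hyperbolicity}, J. Differential Geom. \textbf{129} (2025).

\bibitem[HX13]{HX}
C.~D. Hacon and C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013), 161--195.

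\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{Kol04}
J.~Koll\'ar, \emph{Seifert $G_m$-bundles}, arXiv:math/0404386.

\bibitem[Kol13]{Kol13}
J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math., vol.~200, Cambridge Univ. Press, 2013.

\bibitem[KS06]{KS}
M.~Kontsevich and Y.~Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, The unity of mathematics, Progr. Math., vol.~244, Birkh\"auser, 2006, pp.~321--385.

\bibitem[LZ17]{LZ}
S.~S.~Y. Lu and D.-Q. Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. \textbf{726} (2017), 173--186.

\bibitem[MN15]{MN}
M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015), 365--404.

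\bibitem[NX16]{NX}
J.~Nicaise and C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016), 1645--1667.

\bibitem[Ope26]{OAI}
OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026.

\bibitem[Pol91]{Pol}
E.~A. Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math., vol.~52, Part 1, Amer. Math. Soc., 1991, pp.~163--171.

\bibitem[Ros03]{Ros}
J.-P. Rosay, \emph{Poletsky theory of disks on holomorphic manifolds}, Indiana Univ. Math. J. \textbf{52} (2003), 157--169.

\bibitem[Sva19]{Sva}
R.~Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. (N.S.) \textbf{25} (2019), Paper No.~67.

\bibitem[Tem16]{Tem}
M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symp., Springer, 2016, pp.~195--285.

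\bibitem[Xu26]{Xu}
Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
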